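\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ms}{\mathsf M}
\newcommand{\Gs}{\mathsf G}
\newcommand{\Ks}{\mathsf K}
\newcommand{\Ws}{\mathsf W}
\newcommand{\Ss}{\mathsf S}
\newcommand{\Bs}{\mathsf B}
\newcommand{\zb}{\mathbf z}
\newcommand{\eps}{\epsilon}
\renewcommand{\Im}{\operatorname{Im}}

\title{Critical Ising model with duality defects and chiral conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
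We study the critical Ising model on the square lattice in the presence of $n$ open Kramers--Wannier duality defects, ending at $2n$ dislocations in arbitrary positions. We prove that its normalized partition function is asymptotic to a holomorphic conformal block of $2n$ fields of weight $\frac1{16}$, with a polynomial rate of convergence. The block is selected by the isotopy class of the defect lines. Thus the individual Ising conformal blocks, with their fractional spin and their non-abelian monodromy, are scaling limits of lattice partition functions.
\end{abstract}

\section{Introduction}

Consider the Ising model on the square lattice with critical coupling $\frac12\log(1+\sqrt2)$. A \emph{duality defect}, or \emph{seam}, is a line along which the model is glued to its own Kramers--Wannier dual. It consists of a zigzag of couplings $\pm i\pi/4$, and deforming it does not change the partition function. A seam can end at a \emph{dislocation}, that is, at a place where a train-track of the lattice stops. Take $n$ disjoint seams, the $j$-th one running from $a_j$ to $b_j$, and let $\Z$ be the ratio of the partition functions with and without them, in infinite volume. The definitions are in Sections~\ref{sec:2} and~\ref{sec:3}. Here is an informal version of our main result; the precise one is Theorem~\ref{thm:main}.

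\begin{thm}\label{thm:intro}
There is a constant $C\neq0$ such that, when the mutual distances of the dislocations tend to infinity at a common rate,
\[
\Z\sim C^n\,\kappa^{-\sum_j\Im(a_j-b_j)}\,\F(a_1,b_1,\dots,a_n,b_n),
\]
away from the zeros of $\F$. The constant $\kappa$ is Onsager's partition function per edge, and $\F$ is the holomorphic function given by
\begin{equation}\label{eq:F}
\F^2=\prod_{j=1}^n\Bigl(\frac{a_j-b_j}{i}\Bigr)^{-\frac14}\cdot\frac1{2^n}\sum_{\eps\in\{\pm1\}^n}\ \prod_{j<k}\left(\frac{(a_j-a_k)(b_j-b_k)}{(a_j-b_k)(b_j-a_k)}\right)^{\frac{\eps_j\eps_k}4},
\end{equation}
with branches determined by the seams.
\end{thm}

The function $\F$ is the Ising conformal block in which every pair $a_j,b_j$ fuses to the identity, see \cite{DSZ,AS}. Its analytic continuations span the $2^{n-1}$-dimensional space of blocks, which also describes the non-abelian anyons of Moore and Read \cite{MR,NW}. For $n=1$, the theorem says that the end of a seam is a field of conformal weights $(\frac1{16},0)$.

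\begin{rem}
Duality defects were studied in conformal field theory in \cite{OA,FFRS}. The lattice defects used here are those of Aasen, Mong and Fendley \cite{AMF}, who derived the conformal spin $\frac1{16}$ from exact transformation rules. Convergence of the ordinary spin correlations is due to Dub\'edat \cite{Dub1,Dub2} and to Chelkak, Hongler and Izyurov \cite{CHI}. These correlations are single-valued sums of products of a block and a conjugate block. We know of no earlier proof that a single block is the limit of Ising partition functions.
\end{rem}

Our point of departure is the same as in de Tili\`ere's comparison of the critical Ising model with spanning trees \cite{dT}: the square of the partition function is the determinant of a Kasteleyn matrix, and at criticality this matrix is closely related to a Laplacian. That work deals with the effect of a boundary. We apply the determinant identity to lattices with dislocations and to complex couplings. At large scales, the kernel of the Kasteleyn matrix splits into a holomorphic and an antiholomorphic part. Around a dislocation, only the first one changes sign. This is why the limit is chiral, and why its square is the free field sum~\eqref{eq:F}.

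As in \cite{CHI}, we compute a discrete logarithmic derivative and integrate it. The a priori estimates of \cite{CHI} rely on real couplings and are not available here. They are replaced by a Liouville theorem for one dislocation, proved by a Wiener--Hopf argument. The logarithmic derivative is then read from the relative position of isotropic subspaces of $\CC^6$.

\medskip
\noindent\textbf{Outline of the paper}
\begin{itemize}
\item \underline{Section \ref{sec:2}}. Loop form of the Ising model. The squared partition function as a determinant, in finite and in infinite volume.
\item \underline{Section \ref{sec:3}}. Dislocations, seams and conformal blocks. Statement of Theorem~\ref{thm:main}.
\item \underline{Section \ref{sec:4}}. One dislocation: asymptotics of solutions, Liouville theorem, explicit zero mode.
\item \underline{Section \ref{sec:5}}. Several dislocations: the continuous problem, and approximation of lattice solutions.
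\item \underline{Section \ref{sec:6}}. Variation of $\Z$ when a dislocation moves. End of the proof of Theorem~\ref{thm:main}.
\end{itemize}

\section{Squared Ising partition function, complex couplings}\label{sec:2}

\subsection{Ising model and diagrams}

A \emph{diagram} $\Ms$ is a connected $4$-regular plane graph drawn with smooth edges. Its vertices are called \emph{crossings}. At each crossing the four legs are numbered $0,1,2,3$ and leave in directions $\nu_k=i^k\nu_0$, $|\nu_0|=1$. A crossing can be smoothed in two ways, $(01)(23)$ and $(12)(30)$, to which we give complex weights $(\alpha,\alpha')\neq(0,0)$. When $\Ms$ is finite, set
\[
Z(\Ms)=\sum_{\text{smoothings of all crossings}}\sqrt2^{\,\#\text{loops}}\prod\text{weights}.
\]
Color the faces of $\Ms$ black and white. Let $\Gs=(\mathsf V,\mathsf E)$ be the graph whose vertices are the black faces and whose edges are the crossings. If legs are numbered so that the smoothing of weight $\alpha$ cuts the edge of $\Gs$, the Fortuin--Kasteleyn expansion and Euler's formula give
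\begin{equation}\label{eq:FK}
2^{|\mathsf V|/2}Z(\Ms)=\sum_{\sigma\in\{\pm1\}^{\mathsf V}}\ \prod_{e=xy\in\mathsf E}\bigl(\alpha_e+\sqrt2\,\alpha'_e\mathbf 1_{\sigma_x=\sigma_y}\bigr).
\end{equation}
So $Z(\Ms)$ is an Ising partition function, with $e^{2J}=1+\sqrt2\,\alpha'/\alpha$. We mostly use two kinds of weights:
\begin{itemize}
\item \emph{critical weights} $(1,1)$, for which $e^{2J}=1+\sqrt2$;
\item \emph{seam weights} $(A,A^{-1})$ with $A=e^{3i\pi/8}$, for which $e^{2J}=\pm i$.
\end{itemize}

\subsection{Propagation equations}

A \emph{section} $\phi$ is a function along the edges of $\Ms$ which is multiplied by $e^{-iW/2}$ when the tangent turns by an angle $W$. It depends on one complex number per edge. At a crossing, let $\phi_0,\dots,\phi_3$ be its values on the legs. Put $\omega=e^{i\pi/4}$, $t=\alpha+\omega\alpha'$ and $t'=\omega\alpha+\alpha'$. The \emph{propagation equations} are
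\begin{equation}\label{eq:prop}
t\,(\phi_1+\phi_3)=t'\,(\phi_0+\phi_2),\qquad t'\,(\phi_1-\phi_3)=i\,t\,(\phi_0-\phi_2).
\end{equation}
Up to unimodular factors, they are unchanged when the numbering is shifted by one and $\alpha,\alpha'$ are exchanged. Two solutions $\phi,\psi$ satisfy
\begin{equation}\label{eq:bil}
\sum_{k=0}^3\nu_k\phi_k\psi_k=0.
\end{equation}
Since the product of $\phi\psi$ with the unit tangent is constant along an edge, \eqref{eq:bil} can be summed over any set of crossings, leaving only boundary terms.

For seam weights $t'=0$, and the equations read
\begin{equation}\label{eq:seam}
\phi_2=\phi_0,\qquad\phi_3=-\phi_1.
\end{equation}
For critical weights $t=t'$. On the grid $\ZZ^2$, naming legs by their directions, we get
\begin{equation}\label{eq:CR}
\phi_{\rm N}+\phi_{\rm S}=\phi_{\rm E}+\phi_{\rm W},\qquad \phi_{\rm N}-\phi_{\rm S}=i(\phi_{\rm E}-\phi_{\rm W}).
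\end{equation}
Eliminating the horizontal edges, the values $p$ on vertical edges satisfy
\begin{equation}\label{eq:Duffin}
p(z+1+i)-p(z)=i\bigl(p(z+1)-p(z+i)\bigr),
\end{equation}
and so do the values on horizontal edges. Hence these values are discrete harmonic on each of the two diagonal sublattices. In particular, a solution which is defined outside a finite set and tends to $0$ at infinity is $O(1/|z|)$, by the asymptotics of the potential kernel \cite{LL}. If it is defined everywhere, it vanishes.

For a finite diagram, let $\Ks$ be the square matrix of the system \eqref{eq:prop}, with every equation divided by $\sqrt2$.

\begin{prop}\label{prop:det}
We have $Z(\Ms)^2=\varepsilon\det\Ks$, where $|\varepsilon|=1$ and $\varepsilon$ does not depend on the weights.
\end{prop}

\begin{proof}
Both sides are homogeneous quadratic in each pair of weights. So we may take $\alpha=e^{-J}$ and $\alpha'=\sqrt2\sinh J$ with $J>0$; then $tt'=\omega\cosh2J$. Orient the edges with black faces on the right, so that legs $0$ and $2$ are incoming. The equations become
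\[
\phi_1=\frac{\omega}{\cosh2J}\,\phi_0+\bar\omega\tanh(2J)\,\phi_2,\qquad
\phi_3=\frac{\omega}{\cosh2J}\,\phi_2+\bar\omega\tanh(2J)\,\phi_0 .
\]
Write them as $(I-\Ws)\phi=0$. Up to a unimodular constant, $\det\Ks=\prod_e\cosh(2J_e)\det(I-\Ws)$.

Expand $\det(I-\Ws)$ over collections of edge-disjoint oriented cycles. Such cycles turn at every crossing, so they do not cross themselves. The phase collected along each of them is $e^{\pm i\pi}=-1$, and all terms are positive. The result is the dimer partition function $Z_{\rm dimer}$ of the graph $\Gs^{\rm Q}$, obtained by replacing each crossing with a square. The sides of the square have weights $1/\cosh 2J$ and $\tanh2J$, and the other edges have weight $1$. We now use the identity
\[
Z_{\rm Ising}(\Gs,J)^2=2^{|\mathsf V|}\prod_e\cosh(2J_e)\;Z_{\rm dimer}(\Gs^{\rm Q}),
\]
see \cite{Dub1,BdT} and \cite[Section 2.3]{dT}. It holds for all connected plane graphs, as one sees from the case of simple graphs by letting some couplings tend to $0$ or $\infty$. Together with \eqref{eq:FK}, it proves the proposition.
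\end{proof}

\subsection{Local modifications of the critical model}

Let $\Ms$ be an infinite diagram which, outside a bounded set, coincides with the grid $\ZZ^2$ with critical weights. Cut both diagrams along a large box $\Lambda$ of the Ising lattice, with free boundary conditions, and define
\[
\Z=\lim_{\Lambda}\,Z(\Ms_\Lambda)/Z(\ZZ^2_\Lambda).
\]
By \eqref{eq:FK}, the ratio is the expectation of a fixed function of finitely many spins, so the limit exists. Recall that the critical Ising model has a unique Gibbs measure; this measure is therefore mixing, and its spin correlations tend to $0$.

Let $D$ be a finite set of crossings, with $2m$ boundary edges. Boundary values of sections form a space $\CC^{2m}$. We equip it with the non-degenerate bilinear form
\[
\langle\phi,\psi\rangle=\sum_{e\in\partial D}\nu_e\,\phi(e)\psi(e),
\]
where $\nu_e$ is the unit tangent pointing out of $D$. An \emph{exterior solution} is a section which satisfies \eqref{eq:prop} at all crossings outside $D$ and tends to $0$ at infinity. Let $\LL$ be the space of boundary values of exterior solutions, and $\I$ that of solutions inside $D$. By \eqref{eq:bil}, both are isotropic.

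There are $2|D|$ equations and $2|D|-m$ edges inside $D$. Evaluate these equations on the basis vectors of the inner edges and on $m$ boundary vectors $x_1,\dots,x_m$. Let $\Omega(x_1,\dots,x_m)$ be the resulting determinant. This is an alternating form, which depends only on $D$ and on its weights, and which vanishes when one argument belongs to $\I$.

\begin{prop}\label{prop:inf}
We have $\Z\ne0$ if and only if no nonzero solution on $\Ms$ tends to $0$ at infinity. In this case $\I$ and $\LL$ are complementary of dimension $m$. If the weights inside $D$ are changed, and primes denote the new quantities, then
\begin{equation}\label{eq:ratio}
(\Z'/\Z)^2=\Omega'(\LL)/\Omega(\LL),
\end{equation}
where both forms are evaluated on the same basis of $\LL$.
\end{prop}

\begin{proof}
Fix a box $D_0$ containing $D$ and the modification, with $2m_0$ boundary edges. The matrix $\Ks$ of $\ZZ^2_\Lambda$ is invertible. So the unknowns outside $D_0$ can be eliminated, which leaves $m_0$ equations on $\partial D_0$. They define the space $\LL_\Lambda$ of boundary values of solutions in $\Lambda\setminus D_0$. The elimination contributes the same factor to the determinants of $\Ms_\Lambda$ and of $\ZZ^2_\Lambda$.

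For $\ZZ^2_\Lambda$, the entries of $(I-\Ws)^{-1}$ have the same modulus as the Kadanoff--Ceva correlators $\frac12\langle\sigma_x\mu_f\sigma_{x'}\mu_{f'}\rangle$, see \cite{KC,Dub1,CCK}. By the high temperature expansion they are bounded by $\langle\sigma_x\sigma_{x'}\rangle$, which tends to $0$ with the distance, uniformly in $\Lambda$. A solution in $\Lambda\setminus D_0$, extended by zero, is the image under $\Ks^{-1}$ of a source in $D_0$ that is bounded in terms of its boundary values. Hence every limit of $\LL_\Lambda$ lies in the space $\LL_\infty$ of boundary values of solutions outside $D_0$ that tend to $0$. The latter is isotropic, so it has dimension at most $m_0$, and $\LL_\Lambda\to\LL_\infty$.

Consider the square system made of the equations in $D_0$ and of $m_0$ equations defining $\LL_\infty$. Its solutions are the solutions on the whole diagram that tend to $0$, so it is invertible for the grid. Passing to the limit in Proposition~\ref{prop:det}, its determinant for $\Ms$ is $\Z^2$, up to a nonzero factor independent of the weights in $D_0$. This gives the first claim. The others follow by solving first the equations outside $D$.
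\end{proof}

\section{Statement of main result}\label{sec:3}

\subsection{Dislocations and seams}

Fix $2n$ distinct points $a_1,b_1,\dots,a_n,b_n$ of $\ZZ^2\subset\CC$, called \emph{dislocations}. Keep all sites and all horizontal edges of $\ZZ^2$. The south leg of each $a_j$ and the north leg of each $b_j$ are left dangling; we call them \emph{stubs}. Between two consecutive rows, join the remaining north legs of the lower row to the remaining south legs of the upper row. This is done in increasing order, and vertically far to the left. These edges are drawn with total turning $0$. Thus a vertical train-track starts at each $a_j$, and one ends at each $b_j$. All sites get critical weights. The face containing a stub has odd length, so that the primal and dual Ising lattices are exchanged around a dislocation.

Now join the stub of $a_j$ to the stub of $b_j$ by a smooth simple arc $\gamma_j$, the \emph{seam}, which leaves and arrives heading south. Seams are disjoint, avoid the sites, and meet the edges at right angles. Each such meeting is a crossing with seam weights, the seam forming legs $0$ and $2$. Along a seam the Ising couplings are alternately $i\pi/4$ and $-i\pi/4$. Up to factors at the ends, this is the duality defect of \cite{AMF}.

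We have built a diagram which, after sliding the right halves of some rows, coincides with the grid outside a bounded set. So $\Z$ is defined. Since $-A^2-A^{-2}=\sqrt2$, seam weights are those of the Kauffman bracket \cite{Kau}. By the second Reidemeister move, $\Z$ is unchanged by isotopies of the seams that fix a neighborhood of their ends.

Let $\mathcal C_n$ be the universal cover of the space of $2n$ distinct points of $\CC$. As base configurations, take those where each $a_j$ is vertically above $b_j$ and the abscissae increase with $j$, with straight seams. When the points move, drag the seams along, keeping their end tangents vertical. In this way each $\zb\in\mathcal C_n$ determines a system of seams up to isotopy, and every seam has total turning $0$. Any system of disjoint seams is of this form up to spirals around the ends. A counterclockwise turn of a seam around its end multiplies $\Z$ by $A+\sqrt2A^{-1}=e^{-i\pi/8}$, so nothing is lost by considering $\mathcal C_n$ only.

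\subsection{Conformal blocks}

For $\zb\in\mathcal C_n$ and $\eps\in\{\pm1\}^n$, set
\[
\log\chi_{jk}=\int_{\gamma_j}\int_{\gamma_k}\frac{dz\,dw}{(z-w)^2},\qquad
Q_\eps=\prod_{j<k}\chi_{jk}^{\eps_j\eps_k/4},\qquad\Theta=2^{-n}\sum_\eps Q_\eps .
\]
Then $\chi_{jk}$ is the cross-ratio appearing in \eqref{eq:F}. Powers of $(a_j-b_j)/i$ are positive at base configurations. So the right-hand side of \eqref{eq:F} is a holomorphic function on $\mathcal C_n$, which vanishes exactly where $\Theta$ does. Dilations act on $\mathcal C_n$ and preserve $\Theta$.

\subsection{The theorem}

Let $\mathcal G$ be Catalan's constant, and set
\[
\kappa=(1+\sqrt2)^{1/2}\,e^{\mathcal G/\pi}.
\]
This is Onsager's critical partition function per crossing, for weights $(1,1)$. The sum $\sum_j\Im(a_j-b_j)$ is the net number of sites removed by the dislocations.

\begin{thm}\label{thm:main}
There is a constant $C\neq0$ with the following property. For every $n\ge1$, the right-hand side of \eqref{eq:F} has a holomorphic square root $\F$ on $\mathcal C_n$ such that, for every compact set $\mathcal K\subset\{\F\neq0\}$,
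\[
\Z(\zb)=C^n\,\kappa^{-\sum_j\Im(a_j-b_j)}\,\F(\zb)\,\bigl(1+O(R^{-1/2}\log R)\bigr)
\]
as $R\to\infty$, uniformly over lattice configurations $\zb\in R\,\mathcal K$.
\end{thm}

\begin{rem}
For $n\le2$ the function $\F$ has no zeros. For $n=2$ it is proportional to $(\chi_{12}^{1/4}+\chi_{12}^{-1/4})^{1/2}$. Carrying $a_1$ once around $a_2$ turns this factor into a multiple of $(\chi_{12}^{1/4}-\chi_{12}^{-1/4})^{1/2}$, which is the other four-point block. We do not treat domains with a boundary, or general isoradial graphs.
\end{rem}

\section{One dislocation}\label{sec:4}

\subsection{Lattice spinors}

A \emph{spinor} is an odd function on the double cover of the plane branched at the tips of the stubs. The seams are cuts which select one sheet. By \eqref{eq:seam}, a solution on the diagram is the same thing as a spinor $\phi$ on the edges and stubs of the lattice such that:
\begin{itemize}
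\item $\phi$ satisfies \eqref{eq:CR} at every site;
\item $\phi$ takes the same value on the stubs of $a_j$ and of $b_j$, for every $j$.
\end{itemize}
The second condition holds because seams have total turning $0$.

Let $d(z)$ be $1$ plus the distance from $z$ to the nearest dislocation, and let $\|\phi\|=\sup d^{1/2}|\phi|$. The next lemma also applies when there is a single dislocation. Its constants depend only on $n$.

\begin{lem}\label{lem:interp}
Suppose that $\|\phi\|\le1$ and that $\phi$ satisfies \eqref{eq:CR} at all sites with $d\ge10$. Then there are a smooth spinor $u$ and a smooth single-valued function $v$, both $O(d^{-1/2})$ and vanishing near the dislocations, such that
\[
\phi=u+\xi v+O(d^{-3/2}),\qquad|\bar\partial u|+|\partial v|=O(d^{-5/2}).
\]
Here $\xi$ is a spinor on the edges, of modulus $1$ and independent of $\phi$.
\end{lem}

\begin{proof}
Consider a disc with center $z$ and large radius $r=d(z)/4$. In this disc the lattice is a piece of $\ZZ^2$, through an identification moving points by $O(1)$. Choose a sheet. The values on vertical edges are harmonic on each diagonal sublattice. By the difference estimates for harmonic functions \cite[Section 6.3]{LL}, their first and second differences in a smaller disc are $O(r^{-3/2})$ and $O(r^{-5/2})$. So on the two sublattices they are within $O(r^{-5/2})$ of smooth functions $p^0,p^1$ whose derivatives satisfy the same bounds.

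Put $u=\frac12(p^0+p^1)$ and $v=\frac12(p^0-p^1)$. Equation \eqref{eq:Duffin} gives the bounds on $\bar\partial u$ and $\partial v$. Equation \eqref{eq:CR} gives the horizontal values. Hence $\phi=u+\xi v+O(r^{-3/2})$, where $\xi$ is alternately $\pm1$ on vertical edges and $\pm i$ on horizontal ones.

Changing the sheet changes the signs of $u$ and $v$. Exchanging the sublattices changes the sign of $v$ only. A loop around one dislocation has odd length, so it does both. Therefore $u$ is a spinor and $v$ is single-valued. Local choices differ by $O(r^{-3/2})$ on overlaps, and we glue them with a partition of unity at scale $d$.
\end{proof}

\subsection{Liouville theorem}

In the rest of this section there is a single dislocation $a=0$, with a cut leaving it southwards. We call this the \emph{model lattice}. The model for a dislocation $b$ is obtained by rotating it by $\pi$, which preserves \eqref{eq:CR}. Write $s(\phi)$ for the value on the stub, and set
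\[
h(z)=(2\pi z/i)^{-1/2},\qquad[\phi,\psi]=\sum_e\nu_e\phi(e)\psi(e).
\]
The sum is over the edges leaving a box around $0$. By \eqref{eq:bil}, it does not depend on the box as long as $\phi$ and $\psi$ are solutions in between. On a large box it is a Riemann sum for $\frac1i\oint\phi\psi\,dz$. If $\phi$ and $\psi$ are solutions at all sites of the box, then
\begin{equation}\label{eq:stub}
[\phi,\psi]=i\,s(\phi)s(\psi).
\end{equation}

\begin{lem}\label{lem:exp}
Suppose that $\|\phi\|<\infty$ and that $\phi$ satisfies \eqref{eq:CR} at all sites with $d\geq10$. Then there are numbers $\beta(\phi)$ and $\beta^*(\phi)$ such that, as $z\to\infty$,
\[
\phi=\beta(\phi)\,h+\beta^*(\phi)\,\xi/\bar z+O(d^{-3/2}\log d).
\]
For two such spinors, $[\phi,\psi]=i\beta(\phi)\beta(\psi)$.
\end{lem}

\begin{proof}
Take $u$ and $v$ from Lemma~\ref{lem:interp}. The function $v$ is the conjugate Cauchy transform of $\partial v=O(d^{-5/2})$. Hence $v=\beta^*/\bar z+O(d^{-3/2})$. The spinor
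\[
\frac1\pi\int\Bigl(\frac wz\Bigr)^{1/2}\frac{\bar\partial u(w)}{z-w}\,d^2w
\]
is $O(d^{-3/2}\log d)$ at infinity and $O(|z|^{-1/2})$ at $0$. Its difference with $u$ is holomorphic and $O(|z|^{-1/2})$, so it is a multiple of $h$. The last claim follows from $\frac1i\oint h^2dz=i$.
\end{proof}

We now use Fourier series along the rows. Put $w=e^{-ik}$ and $\hat p=\sum_xp(x)w^x$. By \eqref{eq:CR}, passing from the south legs of a row to its north legs multiplies $\hat p$ by
\begin{equation}\label{eq:lambda}
\lambda=\frac{1-\tan(k/2)}{1+\tan(k/2)},\qquad 1+\lambda=\frac{2(1+w)}{(1+i)(w-i)}.
\end{equation}
We have $|\lambda|<1$ for $\Im w<0$, and $|\lambda|>1$ for $\Im w>0$.

Bend the cut so that it runs eastwards between rows $-1$ and $0$. Let $p^\downarrow$ be the values on the north legs of row $-1$, and $p^\uparrow$ those on the south legs of row $0$. Then
\[
p^\uparrow(x)=p^\downarrow(x)\quad(x<0),\qquad p^\uparrow(0)=s,\qquad p^\uparrow(x+1)=-p^\downarrow(x)\quad(x\ge0).
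\]
Let $P_+$ and $P_-$ be the parts of $\hat p^\downarrow$ with $x\ge0$ and $x<0$. Decay in the two half-planes corresponds to the conditions
\begin{equation}\label{eq:WH}
\hat p^\downarrow=P_-+P_+=0\ \text{ for }\Im w<0,\qquad\hat p^\uparrow=P_-+s-wP_+=0\ \text{ for }\Im w>0 .
\end{equation}

\begin{lem}\label{lem:liouville}
If $\phi$ satisfies \eqref{eq:CR} at every site and $\phi=O(1/d)$, then $\phi=0$.
\end{lem}

\begin{proof}
By \eqref{eq:stub}, $s(\phi)=0$. The rows are bounded in $\ell^2$, so \eqref{eq:WH} holds. Since $P_+$ and $P_-$ are orthogonal in $L^2$,
\[
0=\int P_-\overline{P_+}=-\int_{\Im w<0}|P_+|^2+\int_{\Im w>0}w\,|P_+|^2 .
\]
Taking the imaginary part and then the real part gives $P_+=0$. Then $P_-=0$, and all rows vanish.
\end{proof}

\subsection{The zero mode}

\begin{lem}\label{lem:f}
There is a spinor $f$ satisfying \eqref{eq:CR} at every site, with $\|f\|<\infty$ and $s(f)=1$. Its values $f_{\rm N}$ on the north leg of the site $0$ and $f_{\rm R}$ on the south leg of the site $1$ are given by
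\[
1+f_{\rm N}=2^{3/4}e^{-\mathcal G/\pi},\qquad 1+f_{\rm R}=\sqrt2\,e^{i\pi/8}.
\]
\end{lem}

\begin{proof}
Define
\[
E(w)=\exp\Bigl(\frac1{2\pi}\int_0^\pi(\pi-\theta)\,\frac{ie^{i\theta}\,d\theta}{e^{i\theta}-w}\Bigr).
\]
This function is holomorphic off the upper half of the unit circle. There, its inner and outer boundary values satisfy $E_-=-wE_+$. Integrating by parts,
\[
\log|E(w)|=-\tfrac12\log|1-w|+\frac1{2\pi}\int_0^\pi\log|e^{i\theta}-w|\,d\theta ,
\]
and inside the disc $\arg E$ is given by the Poisson formula. We find
\[
E(0)=e^{i\pi/4},\qquad E(-1)=2^{-1/2}e^{i\pi/8},\qquad E_+(i)=2^{-1/4}e^{-\mathcal G/\pi}e^{3i\pi/8}.
\]
Moreover $E=O(|1-w|^{-1/2})$ and $E'=O(|1-w|^{-3/2})$ near $1$, while $E'$ has a logarithmic singularity at $-1$.

Let $F=-E/E(-1)$. Put $P_+=\frac{F+1}{1+w}$ inside the unit circle and $P_-=-\frac{F+1}{1+w}$ outside. These functions belong to the Hardy spaces $H^1$, and $P_-(\infty)=0$. They solve \eqref{eq:WH} with $s=1$. On the halves of the circle where they do not vanish, $\hat p^\uparrow=-F$ and $\hat p^\downarrow=F_+$. We define $f$ on the other rows by multiplying by powers of $\lambda$.

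At height $y\ge0$, the vertical values are $-\frac1{2\pi}\int_0^\pi F\lambda^ye^{ikx}dk$. Since $|\lambda|\le e^{-c\min(k,\pi-k)}$, they are $O((1+y)^{-1/2})$. The total variation of $\lambda^y$ is at most $2$. Cutting the integral at $k=1/|x|$ and integrating by parts shows that they are also $O(|x|^{-1/2})$. The lower half-plane is treated in the same way. Hence $\|f\|<\infty$.

Finally $f_{\rm R}=-P_+(0)=-F(0)-1$. On the whole circle, $\hat p^\uparrow=-(F_-+wF_+)/(1+w)$. By \eqref{eq:lambda},
\[
1+f_{\rm N}=-\frac2{1+i}\oint\frac{F_-+wF_+}{w-i}\,\frac{dw}{2\pi i\,w}=-\frac2{1+i}\,F_+(i).
\]
For the last equality, note that the numerator vanishes near $i$. So the pole may be moved inside the disc, and then the term $F_-$ does not contribute.
\end{proof}

By \eqref{eq:stub} and Lemma~\ref{lem:exp}, $\beta(f)^2=1$. We fix the sign of $h$ once and for all so that $\beta(f)=1$.

\section{Several dislocations}\label{sec:5}

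Fix a small $\varrho>0$. A configuration is \emph{regular at scale $R$} if all distances between dislocations are at least $\varrho R$, if $|a_j-b_j|\le R/\varrho$ for all $j$, and if $|\Theta|\ge\varrho$. Different pairs may be arbitrarily far from one another. In this section and the next, configurations are regular at scale $R$, and constants depend only on $n$ and $\varrho$. Note that $|Q_\eps|$ is bounded above and below.

\subsection{The continuous problem}

Let $\Hc$ be the space of holomorphic spinors which tend to $0$ at infinity and have at most inverse square root singularities at the dislocations. They are polynomials of degree less than $n$ divided by $\prod_j\sqrt{(z-a_j)(z-b_j)}$, so $\dim\Hc=n$. For $U\in\Hc$, define coefficients by
\[
U(z)\sim\beta_{a_j}(U)\,h(z-a_j)\quad(z\to a_j),\qquad U(z)\sim\beta_{b_j}(U)\,h(b_j-z)\quad(z\to b_j),
\]
on the sheet selected by the seams.

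\begin{lem}\label{lem:cont}
The map $U\mapsto(\beta_{a_j}(U)-\beta_{b_j}(U))_{j}$ is a bijection from $\Hc$ to $\CC^n$. If the image of $U$ is bounded by $1$, then $U=O(d^{-1/2})$ where $d\geq2$. The preimage $U_*$ of $(-i,0,\dots,0)$ satisfies $\beta_{b_1}(U_*)=-\beta_{a_1}(U_*)$ and
\begin{equation}\label{eq:Ustar}
U_*(z)=\frac1{2i}\,h(z-a_1)\Bigl(1+4(z-a_1)\,\partial_{a_1}\log\F+O\bigl(|z-a_1|^2R^{-2}\bigr)\Bigr).
\end{equation}
Here $\partial_{a_1}\log\F$ stands for half the logarithmic derivative of \eqref{eq:F}.
\end{lem}

\begin{proof}
Let $\Phi_j(z)=\sqrt{(z-a_j)/(z-b_j)}$, cut along $\gamma_j$ and equal to $1$ at infinity. Then $\chi_{jk}^{1/2}=\Phi_k(a_j)/\Phi_k(b_j)$. There is a number $\ell_j$, of modulus $\sqrt{2\pi|a_j-b_j|}$, such that
\begin{equation}\label{eq:ell}
\Phi_j^{-1}\sim\ell_j\,h(z-a_j)\ \text{ at }a_j,\qquad\Phi_j\sim\ell_j\,h(b_j-z)\ \text{ at }b_j .
\end{equation}
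That the same number appears twice is clear for a base configuration, and follows in general by continuity. Define
\[
U_1(z)=\frac{\Phi_1(z)}{z-a_1}\sum_{\eps:\,\eps_1=1}Q_\eps\prod_{k\ge2}\Bigl(\frac{\Phi_k(z)}{\Phi_k(a_1)}\Bigr)^{\eps_k}\ \in\Hc .
\]

Let $j\ge2$. Terms with $\eps_j=-1$ contribute to $\beta_{a_j}$, and terms with $\eps_j=1$ to $\beta_{b_j}$. Compare two terms differing only in $\eps_j$, and put $\Psi=\prod_{k\ne j}\Phi_k^{\eps_k}$. Their weights satisfy $Q_+\Psi(b_j)=Q_-\Psi(a_j)$. We also have $\Phi_j(a_1)^2=(a_1-a_j)/(a_1-b_j)$. By \eqref{eq:ell} the two contributions are equal, so $\beta_{a_j}(U_1)=\beta_{b_j}(U_1)$.

The residues of $U_1^2$ sum to zero, so $\beta_{b_1}=\pm\beta_{a_1}$. The same relation between weights shows that the sum in the definition of $U_1$ equals $2^{n-1}\Theta$ both at $a_1$ and at $b_1$. For a base configuration, the prefactor $\Phi_1/(z-a_1)$ has opposite coefficients at $a_1$ and $b_1$. Hence $\beta_{b_1}(U_1)=-\beta_{a_1}(U_1)$, and this number has modulus of order $R^{-1/2}$.

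So $U_*$ is a multiple of $U_1$. Using the other indices in place of $1$, we see that the map is onto, hence bijective. The bound follows from the explicit formula. Finally, when $\eps_1=1$, the logarithmic derivative of $\prod_{k\ge2}\Phi_k^{\eps_k}$ at $a_1$ is $2\partial_{a_1}\log Q_\eps$. The coefficient of $z-a_1$ in \eqref{eq:Ustar} is therefore
\[
-\frac1{2(a_1-b_1)}+2\,\partial_{a_1}\log\Theta=4\,\partial_{a_1}\log\F.\qedhere
\]
\end{proof}

\subsection{Approximation of lattice spinors}

Within a distance $\varrho R/2$ of a dislocation, the lattice is the model lattice or its rotation. So $f$ and the bracket $[\cdot,\cdot]$ make sense there.

\begin{lem}\label{lem:approx}
Suppose that $\|\phi\|\le1$ and that $\phi$ satisfies \eqref{eq:CR} at all sites with $d\ge10$. Then there is $U\in\Hc$ such that $\phi=U+O(1/d)$ where $d\geq2$. Around $a_j$ we have $[\phi,f]=i\beta_{a_j}(U)+O(R^{-1/2})$. If $\phi$ satisfies \eqref{eq:CR} at all sites near a dislocation $c$, then its value on the stub of $c$ is $\beta_c(U)+O(R^{-1/2})$.
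\end{lem}

\begin{proof}
Take $u$ and $v$ from Lemma~\ref{lem:interp}. As before, $v=O(1/d)$. Let $\Phi=\prod_j\Phi_j$ and $\bar d=\min(d,R)$. For $w\in\CC$, let $\eta(w)=-1$ if the dislocation closest to $w$ is some $a_j$, and $\eta(w)=1$ otherwise. When $z$ and $w$ are at distance at least $1$ from the dislocations,
\[
|\Phi(z)/\Phi(w)|^{\eta(w)}=O\bigl((\bar d(w)/\bar d(z))^{1/2}\bigr).
\]
Consider the spinor
\[
u_0(z)=\frac1\pi\int\Bigl(\frac{\Phi(z)}{\Phi(w)}\Bigr)^{\eta(w)}\frac{\bar\partial u(w)}{z-w}\,d^2w .
\]
It is $O(d^{-3/2}\log d)$ for $2\le d\le R$, and $O(1/d)$ for $d\ge R$. It has at most inverse square root singularities. So $U=u-u_0$ belongs to $\Hc$, which proves the first claim.

For the second claim, compute $[\phi,f]$ on a box of size comparable to $R$. There $\phi=U+O(1/R)$ and $f=h+O(1/R)$, and both main terms are $O(R^{-1/2})$. The third claim follows from the second one and \eqref{eq:stub}, after a rotation by $\pi$ if $c=b_j$.
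\end{proof}

\section{Moving a dislocation}\label{sec:6}

\subsection{Moves as changes of weights}

The dislocation $a_1$ can be moved by one or two steps by changing the weights on a set $D$ of one or two crossings. We first arrange, by an isotopy, that only $\gamma_1$ comes near $a_1$, and that it leaves straight down.
\begin{itemize}
\item \emph{Upwards.} The set $D$ consists of the first one or two sites on the train-track starting at $a_1$. Giving them seam weights prolongs the seam and moves the dislocation up.
\item \emph{To the right.} Consider the three vertical strands below $a_1$ and its next two neighbors on the right. The first strand is the seam. Insert a crossing between the first and second strands. For two steps, insert above it a crossing between the second and third strands. These crossings form $D$. Give weight $1$ to the smoothing that keeps the strands side by side and $0$ to the other one. This changes neither $\Z$ nor the solutions. Giving them seam weights instead moves the dislocation to the right.
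\end{itemize}
Let $e\in\{i,2i,1,2\}$ be the displacement, and $\Z'$ the new value of $\Z$. A vertical move shifts the abscissae of dislocations by $O(1)$ if another dislocation lies in a nearby row. This does not matter for the next statement.

\begin{prop}\label{prop:move}
For $R$ large enough, $\Z\neq0$ and
\[
\frac{\Z'}{\Z}=\kappa^{-\Im e}\times
\begin{cases}
1+O(R^{-1/2})&\text{if }e\in\{1,i\},\\
1+e\,\partial_{a_1}\log\F+O(R^{-3/2}\log R)&\text{if }e\in\{2,2i\}.
\end{cases}
\]
\end{prop}

The next three sections prove this proposition. We use the notation of Proposition~\ref{prop:inf}. One boundary edge of $D$ is the seam, and we write $s(x)$ for the value of a boundary vector $x$ on this edge. For solutions outside $D$ we then have
\[
\langle\phi,\psi\rangle=[\phi,\psi]-i\,s(\phi)s(\psi).
\]
The boundary vector of $f$, still denoted by $f$, belongs to $\I$.

\subsection{Exterior solutions}

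\begin{lem}\label{lem:ext}
For $R$ large enough, $\Z\neq0$. An exterior solution $\phi$ with boundary vector $x$ satisfies $\|\phi\|=O(|x|)$, and
\begin{equation}\label{eq:ext}
\phi=\langle x,f\rangle\,U_*+O(|x|/d)\quad\text{for }2\le d\le R,\qquad s(x)=-\frac{\langle x,f\rangle}{2i}+O(|x|R^{-1/2}).
\end{equation}
\end{lem}

\begin{proof}
An exterior solution is $O(1/|z|)$, so we may normalize it by $\|\phi\|=1$. Let $U$ be given by Lemma~\ref{lem:approx}. Up to errors $O(R^{-1/2})$, we have $\beta_{a_j}(U)=\beta_{b_j}(U)$ for $j\ge2$, as well as $s(x)=\beta_{b_1}(U)$ and $\langle x,f\rangle=i(\beta_{a_1}(U)-\beta_{b_1}(U))$. By Lemma~\ref{lem:cont},
\begin{equation}\label{eq:ext2}
\phi=\langle x,f\rangle\,U_*+O(R^{-1/2}d^{-1/2})+O(1/d),\qquad s(x)=-\frac{\langle x,f\rangle}{2i}+O(R^{-1/2}).
\end{equation}

Suppose that, along a sequence with $R\to\infty$, either $x\in\I$ or $x\to0$. In both cases $\langle x,f\rangle\to0$. By \eqref{eq:ext2}, the supremum defining $\|\phi\|$ is then attained at bounded distance from some dislocation. Around it, a subsequence converges to a nonzero spinor on the model lattice which is $O(1/d)$. This limit extends to a solution at every site; if $x\to0$, we extend it by zero inside $D$. This contradicts Lemma~\ref{lem:liouville}.

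The case $x\in\I$ shows that $\Z\neq0$, by Proposition~\ref{prop:inf}. The case $x\to0$ shows that $\|\phi\|=O(|x|)$. Then \eqref{eq:ext} follows from \eqref{eq:ext2}.
\end{proof}

On the model lattice, consider solutions $\phi$ outside $D$ with $\|\phi\|<\infty$, completed by the value $s=-\beta(\phi)$ on the seam. Let $\LL_0$ be the space of their boundary vectors. By Lemma~\ref{lem:liouville}, such a solution is determined by its boundary vector, and we identify the two. By Lemma~\ref{lem:exp}, $\LL_0$ is isotropic. Moreover $\LL_0\cap\I=\{0\}$. Indeed, pairing with $f$ shows that an element of the intersection has $s=\beta$, so $\beta=0$ and Lemma~\ref{lem:liouville} applies. The same argument applies to the space $\I'$ of the moved dislocation.

By \eqref{eq:ext} and \eqref{eq:Ustar}, every limit of $\LL$ as $R\to\infty$ is contained in $\LL_0$. Since $\dim\LL=m$ and $\dim\LL_0\le m$, the space $\LL$ converges to $\LL_0$. Hence, for $R$ large,
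\[
\LL=\{x+\Ss x:\ x\in\LL_0\},\qquad\I'=\{g+\Bs g:\ g\in\I\},
\]
for linear maps $\Ss:\LL_0\to\I$ and $\Bs:\I\to\LL_0$. We have $\Ss\to0$, and $\Bs$ does not depend on the configuration. Since all four spaces are isotropic, the forms $\langle\Ss x,y\rangle$ and $\langle\Bs g,g'\rangle$ are antisymmetric.

Let $H=\{y\in\LL_0:\beta(y)=0\}$. This is the hyperplane of $\LL_0$ orthogonal to $f$. Fix $x_0\in\LL_0$ with $\langle x_0,f\rangle=1$. For $x\in\LL_0$, let $\phi_x$ be the exterior solution with boundary vector $x+\Ss x$, and note that $\langle x+\Ss x,f\rangle=\langle x,f\rangle$. For $y\in H$ we have $s(y)=0$, so
\begin{equation}\label{eq:S}
\langle\Ss x,y\rangle=\langle x+\Ss x,y\rangle=[\phi_x,y].
\end{equation}
We compute the last bracket on a box of size comparable to $R$.

\begin{lem}\label{lem:S}
We have $\Ss=O(R^{-1/2})$. For bounded $x,y\in H$, we have $\langle\Ss x,y\rangle=O(R^{-3/2}\log R)$.
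\end{lem}

\begin{proof}
On the box, $\phi_x=O(R^{-1/2})$ and $y=O(1/R)$ for $y\in H$. With $\langle\Ss x_0,x_0\rangle=0$ and antisymmetry, this gives the first claim.

Now let $x\in H$. Then $\phi_x=O(1/R)$ on the box, by \eqref{eq:ext}. If $y\in H$ also satisfies $\beta^*(y)=0$, then $y=O(R^{-3/2}\log R)$ by Lemma~\ref{lem:exp}, and the bound follows. These $y$ form a subspace of codimension at most one in $H$. By antisymmetry, the bound holds for all $y\in H$.
\end{proof}

\subsection{One step}

Here $D$ is a single crossing. As a function of its weights $(\alpha,\alpha')$, the ratio $\Z(\alpha,\alpha')/\Z$ is a linear form, equal to $1$ at the initial weights. By \eqref{eq:ratio} and Lemma~\ref{lem:S}, its square converges to $\Omega_{\alpha,\alpha'}(\LL_0)/\Omega(\LL_0)$ with error $O(R^{-1/2})$. So the linear form itself converges, at the same rate.

Let $\tilde f\in\LL_0$ be the vector obtained from $f$ by changing the value on the seam to $-1$. The limiting form vanishes at any weights for which $\tilde f$ solves \eqref{eq:prop}. Since $\tilde f$ is isotropic, the first of these two equations implies the second. The limiting form is therefore proportional to
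\[
L(\alpha,\alpha')=t\,(\tilde f_1+\tilde f_3)-t'\,(\tilde f_0+\tilde f_2).
\]
In both cases below, the seam is leg $0$. For seam weights, $t'=0$ and $t=\sqrt2\,e^{i\pi/8}$.

\emph{Upward move.} We have $\tilde f_0+\tilde f_2=f_{\rm N}-1$, and $\tilde f_1+\tilde f_3=f_{\rm N}+1$ by \eqref{eq:CR}. By Lemma~\ref{lem:f},
\[
\frac{L(A,A^{-1})}{L(1,1)}=\frac{\sqrt2\,e^{i\pi/8}(1+f_{\rm N})}{2(1+\omega)}=\frac{2^{1/4}e^{-\mathcal G/\pi}}{2\cos(\pi/8)}=\frac1\kappa .
\]

\emph{Move to the right.} Legs $0,1,2,3$ point south-west, south-east, north-east and north-west, and the initial weights are $(0,1)$. Each leg turns by $\pm\pi/4$ to become vertical. Hence $\tilde f_0+\tilde f_2=e^{i\pi/8}(f_{\rm R}-1)$ and $\tilde f_1+\tilde f_3=e^{-i\pi/8}(f_{\rm R}+1)$. By Lemma~\ref{lem:f},
\[
\frac{L(A,A^{-1})}{L(0,1)}=\frac{\sqrt2\,(1+f_{\rm R})}{2e^{i\pi/8}}=1 .
\]
This proves Proposition~\ref{prop:move} for $e\in\{1,i\}$.

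\subsection{Two steps}

The forms $\Omega$ and $\Omega'$ are multiples of the determinants of the projections onto $\LL_0$ along $\I$ and $\I'$. These projections send $x+\Ss x$ to $x$ and to $x-\Bs\Ss x$. By \eqref{eq:ratio}, $(\Z'/\Z)^2$ is a constant multiple of $\det(I-\Bs\Ss)$.

Put $g=\Ss x_0$ and $\Ss_0x=\langle x,f\rangle\,g-\langle x,g\rangle\,f$. The form $\langle(\Ss-\Ss_0)x,y\rangle$ is antisymmetric, vanishes for $x=x_0$, and equals $\langle\Ss x,y\rangle$ on $H\times H$. By Lemma~\ref{lem:S}, $\Ss-\Ss_0=O(R^{-3/2}\log R)$. Since $\Bs$ is antisymmetric, a $2\times2$ computation gives
\[
\det(I-\Bs\Ss_0)=\bigl(1+\langle g,\Bs f\rangle\bigr)^2 .
\]
Applying the one-step result twice fixes both the constant and the sign of the square root. We obtain
\begin{equation}\label{eq:two}
\Z'/\Z=\kappa^{-\Im e}\bigl(1+\langle\Ss x_0,\Bs f\rangle+O(R^{-3/2}\log R)\bigr).
\end{equation}

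It remains to identify $\Bs f$. Take $a_1$ as the origin. The model lattice with the moved dislocation is isomorphic to the original one, by a map which is locally the translation by $e$. Its zero mode $f'(z)=f(z-e)$ has $\beta(f')=s(f')=1$. So $f'\in\I'$ and $f'-f\in H$, which means that $\Bs f=f'-f$.

In local coordinates, $f-h$ is $O(1/d)$ and is harmonic on the diagonal sublattices up to an error $O(d^{-9/2})$. The translation by $e$ preserves these sublattices. By the difference estimate, $f-h$ changes by $O(d^{-2})$ under this translation. Therefore
\[
\Bs f=h(z-e)-h(z)+O(d^{-2})=\frac e{2z}\,h(z)+O(d^{-2}).
\]
Insert this and \eqref{eq:ext} into \eqref{eq:S}, on a box of size comparable to $R$. Using \eqref{eq:Ustar} and $h^2=i/(2\pi z)$, we get
\[
\langle\Ss x_0,\Bs f\rangle=\frac1i\oint U_*(z)\,\frac e{2z}\,h(z)\,dz+O(R^{-3/2})=e\,\partial_{a_1}\log\F+O(R^{-3/2}).
\]
With \eqref{eq:two}, this ends the proof of Proposition~\ref{prop:move}.

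\subsection{Concluding the proof of Theorem \ref{thm:main}}

Set $Y=\Z\,\kappa^{\sum_j\Im(a_j-b_j)}$. Proposition~\ref{prop:move} applies to every $a_j$, and to the reverse moves. It applies to every $b_j$ as well, because the rotation by $\pi$ exchanges the two kinds of dislocations and preserves \eqref{eq:F}. Second derivatives of $\log\F$ are $O(R^{-2})$. So for configurations that are regular at scale $R$, and any local branch of $\F$:
\begin{itemize}
\item a two-step move multiplies $Y/\F$ by $1+O(R^{-3/2}\log R)$;
\item a one-step move, or a two-step move which shifts abscissae, multiplies it by $1+O(R^{-1/2})$.
\end{itemize}

\emph{Step 1: configurations at the same scale.} Fix a base configuration $\zb^0$ with integer coordinates, whose seams have length $1$ and lie in disjoint ranges of heights. Take them so far apart that $|\Theta-1|<\frac12$ remains true when they are shortened. For such configurations, choose the branch of $\F$ with positive real part.

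The set $\{\Theta\ne0\}$ is connected, being the complement of a proper analytic subset of $\mathcal C_n$. Any of its points can be joined to $\zb^0$ within this set by finitely many horizontal or vertical displacements of single dislocations. At scale $R$, such a path can be followed with $O(R)$ two-step moves. Only $O(1)$ of them shift abscissae, and $O(1)$ one-step moves suffice to correct these shifts and the parities. Continue $\F$ along the path, and let $R'$ be an even integer with $|R'-R|\le2$. We get
\begin{equation}\label{eq:step1}
(Y/\F)(\zb)=(Y/\F)(R'\zb^0)\,\bigl(1+O(R^{-1/2}\log R)\bigr).
\end{equation}
By a finite covering argument, this is uniform over $\zb\in R\mathcal K$, for $\mathcal K$ compact in $\{\Theta\neq0\}$.

Since $Y(\zb)$ does not depend on the path, neither does the continuation of $\F$. So $\F$ is single-valued on $\{\Theta\ne0\}$. It is locally bounded on $\mathcal C_n$, hence extends holomorphically.

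\emph{Step 2: the constant.} Let $R$ be even. Comparing $R\zb^0$ with $R'\zb^0$ for $R\le R'\le2R$, as in Step~1, and summing over dyadic scales, we find $C_n\neq0$ such that
\begin{equation}\label{eq:step2}
(Y/\F)(R\zb^0)=C_n\bigl(1+O(R^{-1/2}\log R)\bigr).
\end{equation}
Put $C=C_1$. It remains to show that $C_n=C^n$.

Fix a large even integer $\ell$. Starting from $R\zb^0$, lower the points $a_j$ in turn by two-step moves, until all seams have length $\ell$. When the lengths are about $r$, the configuration is regular at scale $r$, and no abscissa is shifted. Hence $Y/\F$ changes in total by a factor $1+O(\ell^{-1/2}\log\ell)$, uniformly in $R$.

The final diagram is the grid $\ZZ^2$, with weights modified along $n$ vertical segments. So $\Z$ is the expectation, for the critical Ising measure, of a product of $n$ distant translates of one local function. Let $R\to\infty$. By mixing, $Y$ tends to the $n$-th power of its value for a single seam of length $\ell$. The same is true of $\F$, because $\Theta\to1$. Using \eqref{eq:step2} for $n=1$, we obtain $C_n=C^n(1+O(\ell^{-1/2}\log\ell))$. Letting $\ell\to\infty$ gives $C_n=C^n$. Together with \eqref{eq:step1} and \eqref{eq:step2}, this proves Theorem~\ref{thm:main}.\qed

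\end{document}
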